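# The fairness–efficiency frontier of sparse kidney exchange, and the longest cycle in a sparse random graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, to first order, exactly which numbers of transplants can be delivered simultaneously to each class of patients in a sparse random kidney exchange with altruist-initiated chains. The answer is an explicit convex set, and it gives a formula for the price of fairness. The problem contains the longest-path problem for sparse random digraphs, which we solve together with its undirected version. For every $c>1$, the length of the longest cycle in $G(n,c/n)$, divided by $n$, converges to an explicit variational expression $f(c)$. Convergence was previously known for $c\ge20$. We also show that $f(1+\varepsilon)\sim(\frac34+\frac{\pi}{2\sqrt3})\varepsilon^2$.

## 1. Introduction

### Previous results

How many transplants are lost when hard-to-match patients get priority? In the standard dense random model, Dickerson, Procaccia and Sandholm [1] bounded the relative loss, called the *price of fairness*, by $2/33$. McElfresh and Dickerson [2] extended this bound to chains and found that the price vanishes when there are enough altruistic donors. They stress that the dense model is too optimistic, because real exchanges are sparse. For sparse models, [3, 4] prove that long chains help and give bounds on the benefit, without determining the optimum.

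One obstacle is a classical problem: an optimal chain is a longest path. The best previous results on that problem are as follows.

- Ajtai, Komlós and Szemerédi [5] proved Erdős's conjecture that $G(n,c/n)$ has a path of linear length for every $c>1$.
- Anastos and Frieze [6] proved that the length of the longest cycle, divided by $n$, converges for sufficiently large $c$, both in $G(n,c/n)$ and in the random digraph $\vec G(n,c/n)$.
- In the undirected case, Anastos [7] extended this to $c\ge20$. A central limit theorem is known in the same range [8].
- For $c=1+\varepsilon$ with $\varepsilon$ small, the undirected length lies between $1.581\varepsilon^2n$ [9] and $1.7395\varepsilon^2n$ [10]. Finding the constant is Open Question 5.1.3 in [11].

Marinari and Semerjian [12] studied the undirected problem by the non-rigorous cavity method.

### The model

There are $q$ vertex types, divided into *pair types* (a patient with a donor) and *altruist types*. Types can encode blood groups and sensitization levels. The number of vertices of type $i$ tends to infinity and equals $(\mu_i+o(1))n$. We require $\mu_i>0$ for pair types and allow $\mu_i=0$ for altruist types.

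Each arc from type $i$ to type $j$ is present independently with probability $K_{ij}/n$. Altruists have no incoming arcs. We assume that each pair type $j$ has $K_{ij}>0$ for some pair type $i$ and for some altruist type $i$, as happens when there are blood group O donors.

An *exchange* is a vertex-disjoint family of cycles and *chains*, which are paths starting at altruists. Every pair it covers receives a transplant. Chains are uncapped. Cycles may be capped in any way, or forbidden.

For $x,u\ge0$ put
$$D(x\|u)=\sup_{\theta\ge0}\,[u(1-e^{-\theta})-x\theta].$$
This equals $u-x+x\log(x/u)$ if $x<u$, and $0$ otherwise.

A *trajectory of horizon* $T\ge1$ is an array $x_{i,t}\in[0,1]$, $t\in\mathbb Z$, with $x_{i,t}=1$ for $t\le0$ and $x_{i,t}=0$ for $t>T$. Given positive integer weights $w_i$ on the pair types, define
$$u_{i,t}=\begin{cases}1-\exp\big(-\sum_j\mu_jK_{ji}\,x_{j,t-w_i}\big)&\text{for pair types},\\ \mathbf 1\{t\le T\}&\text{for altruist types},\end{cases}$$
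$$J(x)=\sum_i\mu_i\sum_{t\ge1}D(x_{i,t}\|u_{i,t}),\qquad V_T(w)=\min_xJ(x),\qquad V(w)=\inf_TV_T(w).$$

### New results

Limits of random quantities are in probability, and "whp" means with probability tending to one.

**Theorem 1 (the frontier).**

(a) The maximum total weight of the pairs covered by an exchange is $(V(w)+o(1))n$.

(b) The function $V$ extends continuously and homogeneously to all $w\ge0$. Let $\mathcal R_n$ be the set of vectors $z\ge0$ such that some exchange covers at least $nz_j$ pairs of each type $j$. Then $\mathcal R_n$ converges in Hausdorff distance to
$$\mathcal R=\{z\ge0:\ w\cdot z\le V(w)\text{ for all }w\ge0\}.$$

Let $C$ be a set of prioritized types. The $\alpha$-lexicographic rule [1, 2] maximizes the number of transplants, subject to giving $C$ at least a fraction $\alpha$ of the most it could receive.

**Corollary 2 (price of fairness).** If $V(\mathbf 1_C)>0$ and $0\le\alpha<1$, the price of fairness of this rule converges to
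$$1-\frac{\min_{\gamma\ge0}\,[V(\mathbf 1+\gamma\mathbf 1_C)-\gamma\alpha V(\mathbf 1_C)]}{V(\mathbf 1)}.$$

For undirected graphs, let $H$ be the symmetric function on $[0,1]^2$ with
$$H(a,b)=2-(2+ca)e^{-ca}-ca\,e^{-cb}\qquad(a\le b),$$
and put
$$L(a,x)=\max_{0\le y\le1}\,[H(a,y)-cxy].$$

**Theorem 3 (longest cycles).** For every $c>1$, the longest cycle and the longest path have length $(\vec f(c)+o(1))n$ in $\vec G(n,c/n)$ and $(f(c)+o(1))n$ in $G(n,c/n)$, where
$$\vec f(c)=\inf\sum_{t=1}^{T+1}D\big(x_t\,\|\,1-e^{-cx_{t-1}}\big),\qquad f(c)=\frac12\inf\sum_{t=1}^{T+1}L(x_{t-1},x_t).$$
The infima are over all $T\ge1$ and all sequences in $[0,1]$ with $x_0=1$ and $x_{T+1}=0$.

**Theorem 4 (near the threshold).** As $\varepsilon\downarrow0$,
$$\vec f(1+\varepsilon)\sim2\varepsilon^2,\qquad f(1+\varepsilon)\sim\Big(\frac34+\frac{\pi}{2\sqrt3}\Big)\varepsilon^2\approx1.6569\,\varepsilon^2.$$

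We do not treat dynamic arrivals, fixed chain caps, post-match failures, or the endpoint $\alpha=1$.

### Method

We first allow paths to start anywhere, at a fixed penalty. Sections 2–5 solve this penalized problem exactly by constructing primal and dual solutions from fixed points of the cavity equations. Neither uniqueness of the fixed point nor correlation decay is needed. Sections 6 and 7 remove the penalty.

Distributional fixed points are used as in Aldous's objective method [13]; see [14, 15] for matchings. The penalty is inspired by Wästlund [16], and the link between messages and linear programming duality by [17]. Section 5 adapts Aubry's crossing argument [18]. Section 7 uses a depth-first search lemma from [19] on an auxiliary digraph, as in [20].

## 2. A penalized problem

We treat all the models together. The digraph $\vec G(n,c/n)$ is the case of one pair type, $\mu=w=1$, and no altruists. Sections 2–6 do not need altruists to exist. In the undirected case there is one type, and we set
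$$u_t=1-e^{-cx_{t-1}},\qquad J(x)=\tfrac12\sum_{t\ge1}L(x_{t-1},x_t),$$
with $V_T$ and $V$ defined as before. The word "edge" includes arcs.

Each vertex chooses a *state*, which is a set of incident edges that it claims. The empty state is always allowed and has value $0$. The other states are:

| Vertex | Nonempty states | Value |
|---|---|---|
| pair of type $i$ | one in-arc and at most one out-arc | $w_i$ |
| altruist | one out-arc | $0$ |
| undirected | two edges | $1$ |

A *defect* is an edge claimed by exactly one endpoint. Let $Z_\lambda$ be the maximum of the total value minus $\lambda$ times the number of defects.

Call a trajectory *regular* if it is nonincreasing in $t$ and $x_{i,t}\le u_{i,t}$ for all $t\ge1$.

**Proposition 5.** Let $\lambda=T$ in the directed case and $\lambda=T/2$ in the undirected case. Then $Z_\lambda/n\to V_T$. Moreover, $V_T$ is attained by a regular trajectory.

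Changing one edge changes $Z_\lambda$ by $O(1)$, so the Efron–Stein inequality gives $\operatorname{Var}Z_\lambda=O(n)$. It therefore suffices to study $\mathbb EZ_\lambda$. Types with $\mu_i=0$ meet $o(n)$ edges in expectation, and we delete them until Section 7.

The maximum number $\kappa$ of edge-disjoint cycles, ignoring directions, has expectation $o(n)$. Indeed, for each fixed $r$ there are $O(1)$ cycles of length at most $r$ in expectation, and at most $|E|/r$ edge-disjoint longer ones.

### Rounding

Let $Q_v$ be the convex hull of the indicator vectors of the states at $v$. The value extends to a linear function $\mathrm{val}$ on $Q_v$. We use the following property.

> $(*)$ Adjacent vertices of $Q_v$ differ in at most two coordinates.

To see this, take two states differing in at least three edges. They are disjoint and nonempty. Swapping one edge between them (the in-arcs, in the directed case) gives two other states with the same midpoint. So they are not adjacent.

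**Lemma 6.** For any points $z^v\in Q_v$,
$$Z_\lambda\ge\sum_v\mathrm{val}(z^v)-\lambda\sum_{e=vv'}|z^v_e-z^{v'}_e|-\lambda\kappa.$$

*Proof.* The right side is concave in $z$. Take an extreme point $z$ of its set of maximizers, and let $P_v$ be the smallest face of $Q_v$ containing $z^v$. A coordinate $z^v_e$ is fractional exactly when it is nonconstant on $P_v$. Call an edge *tight* if its two coordinates are fractional and equal.

The objective is locally affine along any perturbation within the faces $P_v$ that preserves equality on tight edges. By extremality there is no such nonzero perturbation. Thus $\sum_v\dim P_v\le\#\text{tight}$.

Choose a basis for the directions of each $P_v$ consisting of edge directions of that polytope. By $(*)$,
$$2\sum_v\dim P_v\ \ge\ \#\{\text{fractional coordinates}\}\ \ge\ 2\,\#\text{tight}.$$
So equality holds throughout. Hence every fractional coordinate lies on a tight edge, and the supports of the basis vectors partition the fractional coordinates into pairs.

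The $0/1$ points in the affine hull of $P_v$ therefore form a cube, with one factor for each pair. By $(*)$, every edge of $P_v$ is an edge of this cube. Every vertex of $P_v$ has at least $\dim P_v$ neighbours, so $P_v$ is the whole cube. Thus each pair has two complementary $0/1$ settings, and the settings can be chosen freely.

The pairing splits the tight edges into at most $\kappa$ edge-disjoint closed trails. On each trail, choose the setting of one pair at random with the correct mean. Propagate it so that the endpoints agree on every edge of the trail except possibly the last. Every coordinate keeps its mean, and each trail creates at most one defect. Taking expectations proves the lemma. ∎

### Prices and messages

For a real vector $h$ indexed by the edges at a vertex, write $h(S)=\sum_{e\in S}h_e$ and define
$$\Gamma(h)=\max_S\,[\mathrm{val}(S)+h(S)].$$
For any prices $p_{v,e}\in[-\lambda,\lambda]$, checking each edge gives
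$$Z_\lambda\le\sum_v\Gamma(p_v)+\sum_{e=vv'}|p_{v,e}+p_{v',e}|.\tag{1}$$

Define also
$$m_e(h)=\max_{S\ni e}\,[\mathrm{val}(S)+h(S\setminus e)]-\max_{S\not\ni e}\,[\mathrm{val}(S)+h(S)],$$
where an empty maximum is $-\infty$. This does not depend on $h_e$. Write $\overline m$ for $m$ clamped to $[-\lambda,\lambda]$. Under the *cavity rule*, a vertex receiving messages $h$ sends $\overline m_e(h)$ along $e$.

**Lemma 7.** If $|h_e|\le\lambda$ for all $e$, then
$$\Gamma\big((h-\overline m)/2\big)=\Gamma(h)-\tfrac12\sum_e(h_e+\overline m_e)^+.$$

*Proof.* Let $S^*$ be optimal for $h$, and put $d_e=h_e+\overline m_e$. This number lies between $0$ and $h_e+m_e$. Hence $d_e\ge0$ on $S^*$ and $d_e\le0$ off $S^*$. Also, a state that differs from $S^*$ at $e$ is suboptimal for $h$ by at least $|d_e|$.

By $(*)$, a state $S$ adjacent to $S^*$ is therefore suboptimal by at least $\frac12\sum_{e\in S\triangle S^*}|d_e|$. So for the prices $h-d/2$, no neighbour of $S^*$ is better than $S^*$. Thus $S^*$ remains optimal, and evaluating it gives the formula. ∎

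## 3. From fixed points to finite graphs

We use the standard fact that these random graphs converge locally to Poisson Galton–Watson trees. A vertex of type $i$ has independent $\mathrm{Po}(\mu_jK_{ji})$ in-neighbours and $\mathrm{Po}(K_{ij}\mu_j)$ out-neighbours of each type $j$. In the undirected case it has $\mathrm{Po}(c)$ neighbours.

A *rule* computes the message that a vertex sends along $e$ from the messages received along its other edges. It may use the vertex's type, the edge directions and private randomness. It must be measurable and invariant under relabelling edges.

Let $\nu$ consist of one message law for each sender type and direction. The *star* is a root with the above Poisson neighbours, who send it independent messages with laws $\nu$. We call $\nu$ a *fixed point* if the message the root would send along an additional edge again has the law prescribed by $\nu$.

Write $\mathbb E_*=\sum_i\mu_i\mathbb E_i$, where $\mathbb E_i$ is expectation in the star with root type $i$. At a fixed point, the two messages on an edge of the star are independent given the types, with laws $\nu$. Consequently, under $\mathbb E_*$, sums over the root's edges are invariant under exchanging the two ends of the edge.

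**Lemma 8.** Let $\nu$ be a fixed point of a rule. For each $r$, one can assign to every vertex $v$ of the finite graph an expectation $\langle\cdot\rangle_v$ over its incoming messages and private randomness, so that the following hold.

1. If $|\psi|=O(1+\deg)$, then $n^{-1}\mathbb E\sum_v\langle\psi\rangle_v\to\mathbb E_*\psi$.
2. If $\varphi$ is a bounded measurable function of the two messages on an edge, then
$$\lim_{r\to\infty}\limsup_{n\to\infty}\frac1n\mathbb E\sum_{e=vv'}\big|\langle\varphi_e\rangle_v-\langle\varphi_e\rangle_{v'}\big|=0.$$

*Proof.* Let $\nu^0_{v,e}$ be the law prescribed by $\nu$ for the message from $v$ along $e$. Let $\nu^{r+1}_{v,e}$ be the law of the rule's output when the inputs are independent with laws $\nu^r$. Define $\langle\cdot\rangle_v$ using independent inputs with laws $\nu^r$.

On the limiting tree, reveal the subtree on $v$'s side of $e$ one generation at a time. The fixed-point property says that $\mathbb E\nu^1_{v,e}=\nu^0_{v,e}$. The output law is multilinear in the input laws, and distinct subtrees are conditionally independent. By induction, $(\nu^r_{v,e})_r$ is a martingale with mean $\nu^0_{v,e}$. Together with local convergence, this proves the first claim.

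For the second claim, put $X_{r,s}=\int\varphi\,d(\nu^r_{v,e}\otimes\nu^s_{v',e})$. The two expectations being compared are $X_{r+1,r}$ and $X_{r,r+1}$. The two sides of $e$ are independent given the endpoint types. So each of these quantities is a conditional expectation of $X_{r+1,r+1}$, with respect to a $\sigma$-field that determines $X_{r,r}$. Each is therefore within $\|X_{r+1,r+1}-X_{r,r}\|_2$ of $X_{r,r}$ in $L^2$. This tends to zero because $(X_{r,r})_r$ is a bounded martingale. Local convergence finishes the proof. ∎

**Lemma 9 (upper bound).** Take a fixed point of any rule. Suppose the two messages on an edge determine opposite prices in $[-\lambda,\lambda]$ for its two ends. If $p$ is the root's price vector, then $\limsup\mathbb EZ_\lambda/n\le\mathbb E_*\Gamma(p)$.

*Proof.* Use the prices $\langle p\rangle_v$ in (1). Apply the convexity of $\Gamma$ and Lemma 8. ∎

For laws $\nu$ on $[-\lambda,\lambda]$, define
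$$\mathcal B(\nu)=\mathbb E_*\Big[\Gamma(h)-\tfrac12\sum_e(h_e+\overline m_e)^+\Big].$$

**Lemma 10 (lower bound).** Some fixed point $\nu$ of the cavity rule satisfies $\liminf\mathbb EZ_\lambda/n\ge\mathcal B(\nu)$.

*Proof.* We break ties with noise. A vertex receiving messages $M'_e\in[-\infty,\infty)$ sets $h_e=\overline{M'_e}$. It draws independent $\xi_e$ uniform on $[-\varepsilon,\varepsilon]$ and sends
$$M_e=m_e(h+\xi)+\xi_e.$$
The induced map on laws of clamped messages is weakly continuous. By the Schauder–Tychonoff theorem it has a fixed point $\nu_\varepsilon$. The corresponding unclamped output laws form a fixed point of the noisy rule.

For each edge put
$$s=\mathbf 1\{M+\overline{M'}>0\},\qquad s'=\mathbf 1\{M'+\overline M>0\},\qquad p=(\overline{M'}-\overline M)/2.$$
Almost surely the optimal state $S$ for $h+\xi$ is unique, and $(s_e)$ is its indicator vector.

We claim that
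$$-\lambda|s-s'|=p(s-s').\tag{2}$$
If $s=1$ and $s'=0$, then $\overline M+\overline{M'}$ is both nonnegative and nonpositive. Hence $M>\overline M$, which forces $\overline M=\lambda$ and $p=-\lambda$. The opposite case is symmetric.

Apply Lemma 6 with $z^v=\langle s\rangle_v$. Exchanging the ends of an edge sends $(s,p)$ to $(s',-p)$. By Lemma 8 and (2),
$$\liminf\frac{\mathbb EZ_\lambda}{n}\ge\mathbb E_*\Big[\mathrm{val}(S)-\frac\lambda2\sum_e|s_e-s'_e|\Big]=\mathbb E_*\Big[\mathrm{val}(S)+\sum_ep_es_e\Big].$$

Now $p_es_e\ge h_es_e-\frac12(h_e+\overline M_e)^+$. Also $\mathrm{val}(S)+h(S)\ge\Gamma(h)-4\varepsilon$ and $|\overline M_e-\overline m_e(h)|\le4\varepsilon$. So the last display is at least $\mathcal B(\nu_\varepsilon)-O(\varepsilon)$.

As $\varepsilon\to0$, a subsequence of $\nu_\varepsilon$ converges weakly. The limit is a fixed point of the cavity rule, and $\mathcal B$ is weakly continuous. ∎

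## 4. Proof of Proposition 5: the directed case

### Lower bound

Take $\nu$ from Lemma 10, with $\lambda=T$. At a vertex, let $a$ be the largest message received on an in-arc, or $-\infty$ if there is none. Let $b$ be the maximum of $0$ and the messages received on out-arcs.

A pair has $\Gamma=(w_i+a+b)^+$. Its forward and backward messages are
$$A_i=\overline{\min(w_i+a,-b)},\qquad B_i=\overline{\min(w_i+b,-a)},$$
where the edge being sent along is omitted from $a$ and $b$. An altruist has $\Gamma=b$ and sends $A_i=-b$. Thus $A_i\in[-T,0]$ and $B_i\in[0,T]$.

For real $t$ set
$$x_i(t)=\mathbb P(A_i>t-T),\qquad\theta_i(t)=\sum_jK_{ij}\mu_j\,\mathbb P(B_j\ge T-t).$$
Define $u_i(t)$ from $x$ as in Section 1. For a pair type it equals $\mathbb P(w_i+a>t-T)$. Since $a$ and $b$ are independent, the fixed-point equation gives
$$x_i(t)=u_i(t)e^{-\theta_i(t)}\qquad(0<t<T).$$

Apply the identity $(y+z)^+=\int\mathbf 1\{y>t-T,\ z\ge T-t\}\,dt$ to both terms of $\mathcal B$. This yields
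$$\mathcal B(\nu)=\sum_i\mu_i\Big(\int_0^T\big[u_i(1-e^{-\theta_i})-x_i\theta_i\big]+\int_T^\infty u_i\Big)=\sum_i\mu_i\int_0^\infty D(x_i\|u_i).$$

For each $s\in(0,1)$, the samples $x_i(t-s)$, $t\in\mathbb Z$, form a regular trajectory of horizon $T$. The last expression is the average of $J$ over these trajectories. So $\mathcal B(\nu)\ge V_T$. Once the matching upper bound is proved, almost every one of them is a minimizer.

### Upper bound

Take a minimizer $x$ of $J$. Replacing $x_{i,t}$ by $\min(x_{i,t},u_{i,t})$ in increasing order of $t$ does not increase $J$. So we may assume $x\le u$.

All $x_{i,t}$ with $t\le T$ are positive. Otherwise consider an earliest zero, where $u_{i,t}>0$. Raising it to $\delta$ changes $J$ by $\mu_i\delta\log\delta+O(\delta)$, which is negative for small $\delta$.

Put $\theta_{i,t}=\log(u_{i,t}/x_{i,t})$ for $1\le t\le T$, and $\theta_{i,t}=\infty$ for $t>T$. For pair types put
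$$y_{j,t}=(1-e^{-\theta_{j,t+w_j}})(1-u_{j,t+w_j}).$$
Then $\partial J/\partial x_{i,t}=\mu_i\big(\sum_jK_{ij}\mu_jy_{j,t}-\theta_{i,t}\big)$. This vanishes if $x_{i,t}<1$. If $x_{i,t}=1$, it is nonpositive by minimality and nonnegative because $\theta_{i,t}=0$. Therefore
$$\theta_{i,t}=\sum_jK_{ij}\mu_jy_{j,t}\qquad(1\le t\le T).\tag{3}$$

We turn these equations into a fixed point of a new rule. Each arc carries a forward message $\sigma\in\{0,1\}^T$ and a backward message $\tau\in\{0,1\}^T$. Extend $\sigma_t$ by $1$ for $t\le0$ and by $0$ for $t>T$. At a vertex of type $i$, define for $t\ge1$:

- $I_t$ is the number of in-arcs with $\sigma_{t-w_i}=1$. For an altruist, $I_t=\infty$ if $t\le T$ and $I_t=0$ otherwise.
- $O_t$ is the number of out-arcs with $\tau_t=1$ if $t\le T$, and $O_t=\infty$ otherwise.

Along an out-arc $e'$ and an in-arc $e$, the vertex sends
$$\sigma_{e',t}=\mathbf 1\{I_t\ge1,\ O_t-\tau_{e',t}=0\},\qquad\tau_{e,t}=\mathbf 1\{O_{t+w_i}\ge1,\ I_{t+w_i}-\sigma_{e,t}=0\}.$$

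Consider the compact convex set of message laws for which a sender of type $i$ has $\mathbb E\sigma_t=x_{i,t}$ and $\mathbb E\tau_t=y_{i,t}$. For such laws, $I_t$ and $O_t$ are independent. We have $\mathbb P(I_t\ge1)=u_{i,t}$ and, by (3), $\mathbb P(O_t=0)=e^{-\theta_{i,t}}$. So the rule preserves this set, and Brouwer's theorem gives a fixed point in it.

On each arc put $\pi_t=(\sigma_t+1-\tau_t)/2$ for $1\le t\le T$, extended by $1$ for $t\le0$ and by $0$ for $t>T$. Give the head the price $\sum_{t=1}^T\pi_t-T$, and give the tail its negative.

At a vertex, let $\pi^{\rm in}_t$ be the maximum of $0$ and the values $\pi_{e,t-w_i}$ on in-arcs. For an altruist, let $\pi^{\rm in}_t=\mathbf 1\{t\le T\}$. Let $\pi^{\rm out}_t$ be the minimum of $\mathbf 1\{t\le T\}$ and the values $\pi_{e',t}$ on out-arcs.

The value plus price of a state $\{e,e'\}$ is $\sum_{t\ge1}(\pi_{e,t-w_i}-\pi_{e',t})$. The same formula holds for one-arc states, with $\mathbf 1\{t\le T\}$ replacing the missing term. Hence
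$$\Gamma(p)\le\sum_{t\ge1}(\pi^{\rm in}_t-\pi^{\rm out}_t)^+.$$

Let $k_t$ count the in-arcs with $\sigma=\tau=1$ at index $t-w_i$, together with the out-arcs with $\sigma=\tau=1$ at index $t$. Only indices in $[1,T]$ are counted. We claim that
$$(\pi^{\rm in}_t-\pi^{\rm out}_t)^+\le\mathbf 1\{I_t\ge1,\ O_t\ge1\}-k_t/2.\tag{4}$$
There are four cases, and $k_t=0$ in the first three.

- If $I_t=O_t=0$, then $\pi^{\rm in}_t\le\frac12\le\pi^{\rm out}_t$.
- If $I_t=0<O_t$, then $\pi^{\rm in}_t=0$.
- If $O_t=0<I_t$, then $\pi^{\rm out}_t=1$.
- Suppose both are positive. A counted in-arc forces $I_t=1$. It is then the only counted in-arc, and $\pi^{\rm in}_t=\frac12$. Similarly, a counted out-arc is unique and forces $\pi^{\rm out}_t=\frac12$.

This proves (4). By (3), $\mathbb E_*\sum_tk_t=2\sum_i\mu_i\sum_{t=1}^Tx_{i,t}\theta_{i,t}$. Therefore
$$\mathbb E_*\Gamma(p)\le\sum_i\mu_i\Big[\sum_{t\ge1}u_{i,t}(1-e^{-\theta_{i,t}})-\sum_{t=1}^Tx_{i,t}\theta_{i,t}\Big]=J(x)=V_T.$$
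Lemma 9 completes the proof. ∎

## 5. Proof of Proposition 5: the undirected case

Let $(N_a)_{a\ge0}$ be a Poisson process of rate $c$, and set $F(a,b)=\mathbb P(N_a\ge1,\ N_b\le1)$. Explicitly,
$$F(a,b)=\begin{cases}ca\,e^{-cb}&a\le b,\\(1+cb)e^{-cb}-e^{-ca}&a\ge b.\end{cases}$$
Direct calculation gives
$$H(a,b)=\mathbb P(N_a\ge1,N_b\ge2)+\mathbb P(N_a\ge2,N_b\ge1),\qquad\partial_bH(a,b)=cF(a,b).$$
We have $F\le1-e^{-c}$, and $F$ is strictly increasing in $a$. For $a>0$ it is positive and strictly decreasing in $b$, so $H(a,\cdot)$ is strictly concave.

### Lower bound

Here $\lambda=T/2$. If $h_{(1)}\ge h_{(2)}$ are the two largest inputs, with missing inputs equal to $-\infty$, then $\Gamma=(1+h_{(1)}+h_{(2)})^+$. The cavity rule sends $\overline{\min(1+h_{(1)},-h_{(2)})}$, computed from the other edges.

For a message $X$ with law $\nu$, put
$$x(t)=\mathbb P(X>t-\lambda),\qquad y(t)=\mathbb P(X\ge\lambda-t).$$
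Then $\nu$ is a fixed point exactly when
$$x(t)=F\big(x(t-1),y(t)\big)\quad\text{for almost every }t\in(0,T).\tag{5}$$

At a fixed point, apply the integral identity of Section 4 to $\Gamma$ in both orders, and to the edge term. This gives
$$\mathcal B(\nu)=\frac12\int_0^{T+1}\big[H(x(t-1),y(t))-c\,x(t)y(t)\big]dt=\frac12\int_0^{T+1}L\big(x(t-1),x(t)\big)\,dt.\tag{6}$$
The second equality holds for $t<T$ by (5) and concavity. It holds for $t>T$ because there $x(t)=0$ and $y(t)=1$.

As before, (6) is an average of $J$ over regular trajectories. Lemma 10 gives the lower bound, and the existence of a regular minimizer will follow from the upper bound.

### Upper bound

By Lemmas 7 and 9, it suffices to find a fixed point of the cavity rule with $\mathcal B(\nu)=V_T$. We build one by interlacing two minimizers.

**Step 1: equations for a minimizer.** Every minimizer has $x_t>0$ for $t\le T$. Otherwise, raise the first zero to a small $\delta$. This lowers $L(x_{t-1},x_t)$ by $c\delta$ and raises $L(x_t,x_{t+1})$ by at most $c\delta(1-e^{-c})$, a contradiction.

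Thus $L(x_{t-1},x_t)$ has a unique maximizer $y_t$, with $y_{T+1}=1$, and $J$ is differentiable at $x$. Minimality gives $F(y_{t+1},x_t)\le y_t$, with equality if $x_t<1$. If $y_t>0$, maximality gives $x_t\le F(x_{t-1},y_t)$, with equality if $y_t<1$.

Working backwards from $t=T$, these facts give in turn $y_t>0$, $x_t<1$ and $y_t<1$. Hence
$$x_t=F(x_{t-1},y_t),\qquad y_t=F(y_{t+1},x_t)\qquad(1\le t\le T).\tag{7}$$

**Step 2: minimizers $x\le x'$ that agree at some $t\in[1,T]$ are equal.** By (7), $y_t\le y'_t$ and $y_{t+1}\le y'_{t+1}$. Both inequalities are strict unless $x_{t-1}=x'_{t-1}$.

On the other hand, $y_{t+1}\ge y'_{t+1}$. This is trivial for $t=T$, and otherwise follows from (7) and $x_{t+1}\le x'_{t+1}$. So the two minimizers agree at $t-1$ and $t+1$, and hence everywhere.

**Step 3: any two minimizers interlace.** The maximizer $y$ in $L(a,x)$ is nondecreasing in $a$, and $\partial_xL=-cy$. Hence $L$ is submodular.

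If $x$ and $x'$ are minimizers, submodularity shows that their pointwise minimum is also a minimizer. It agrees with one of them at $t=1$. By Step 2, either $x\le x'$ or $x'\le x$.

Next put $M_t=\max(x_{t+1},x'_t)$ and $m_{t+1}=\min(x_{t+1},x'_t)$ for $0\le t\le T$, with $M_{T+1}=0$ and $m_0=1$. These are trajectories with $m_1=x_1$ and $M_T=x'_T$. Submodularity gives $J(M)+J(m)\le J(x)+J(x')$, so $M$ is a minimizer. Step 2 gives $M=x'$. Thus $x_{t+1}\le x'_t$ for all $t$.

**Step 4: the fixed point.** Given a minimizer $x$, set $\tilde x_t=y_{T+1-t}$ and $\tilde y_t=x_{T+1-t}$, with $\tilde x_{T+1}=0$. This reflection preserves the equations (7). Since $H$ is symmetric, it also preserves
$$\sum_{t=1}^{T+1}H(x_{t-1},y_t)-c\sum_{t=1}^Tx_ty_t.$$
By concavity, this sum equals $2J$ on solutions of (7). So $\tilde x$ is a minimizer too.

By Step 3, after exchanging $x$ and $\tilde x$ if necessary,
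$$x_1\ge\tilde x_1\ge x_2\ge\tilde x_2\ge\dots\ge x_T\ge\tilde x_T.$$
There is therefore a law $\nu$ on $[-\lambda,\lambda]$ whose tail function $x(t)$ equals $x_k$ on $(k-1,k-\frac12)$ and $\tilde x_k$ on $(k-\frac12,k)$. On these intervals, $y(t)=x(T-t)$ equals $y_k$ and $\tilde y_k$ respectively.

Now (7) implies (5), and (6) gives $\mathcal B(\nu)=(J(x)+J(\tilde x))/2=V_T$. ∎

## 6. Continuity in the density

Joining paths will require a few reserved edges. We must show that reserving them costs little, uniformly in $T$. Let $V^\eta$ denote $V$ with all edge probabilities multiplied by $1-\eta$.

**Lemma 11.** $V^\eta\to V$ as $\eta\downarrow0$.

*Proof.* Proposition 5 gives $V^\eta\le V$, since adding edges cannot decrease $Z_\lambda$.

Let $W$ be the largest weight. For $1\le t\le T$, the $t$-th term of $J$ is a continuous function of $\eta$ and the *window* $(x_{t-W},\dots,x_t)$. Call a vector $z$ an *equilibrium* if, at $\eta=0$, the constant window $z$ has $u=z$. In particular its altruist coordinates are $1$. Such a window has zero cost.

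There are at most $2^q$ equilibria. Indeed, let $z$ and $z'$ be equilibria with the same support. Suppose that $\theta=\min z_i/z'_i$, taken over this support, is less than $1$. At a minimizing index, the inequality $1-e^{-\theta s}>\theta(1-e^{-s})$ for $s>0$ gives $z_i>\theta z'_i$, a contradiction. By symmetry $z=z'$.

Fix a small $\delta>0$, and use the maximum norm. By compactness there is $\gamma>0$ with the following property for all small $\eta$. If step $t\in[1,T]$ of a regular trajectory costs less than $\gamma$ and $\|x_{t-W}-x_t\|<\gamma$, then $x_t$ is within $\delta$ of an equilibrium. Otherwise a limit of counterexamples would be a constant window with zero cost and $z\le u$, which is an equilibrium.

Take a regular minimizer for any small $\eta$ and any horizon. Its cost is $O(1)$ by Proposition 5, and monotonicity gives $\sum_t\|x_{t-W}-x_t\|\le qW$. So all but $O(1/\gamma)$ times in $[1,T]$ are spent within $\delta$ of an equilibrium.

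By monotonicity, the times spent near a given equilibrium form an interval. Delete all but the first $W$ and last $W$ entries of each such interval. The resulting trajectory has horizon bounded in terms of $\delta$ alone.

Evaluate this trajectory at $\eta=0$. At most $2^qW$ windows straddle a deletion. Each lies within $\delta$ of an equilibrium, so their total cost is at most some $\omega(\delta)$ that tends to $0$ with $\delta$. The other steps are bounded in number and have unchanged windows. Their total cost changes by $o(1)$ as $\eta\to0$, uniformly in the original horizon.

Thus $V\le V^\eta+\omega(\delta)+o(1)$. Let $\eta\to0$ and then $\delta\to0$. ∎

## 7. Removing the penalty

Couple the graph $G$ so that it contains three independent random graphs $G',G_1,G_2$, with edge probabilities multiplied by $1-\eta$, $\eta/2$ and $\eta/2$ respectively.

A *system* is a family of vertex-disjoint paths and cycles. An *orphan* is a component that is not a chain starting at an altruist.

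**Lemma 12.** For all $\eta,\varepsilon>0$ there is $\delta>0$ with the following property. Take a system in $G'$ with at most $\delta n$ orphans, chosen independently of $G_1$ and $G_2$. In the exchange model, whp $G$ has disjoint chains covering all but $O(\varepsilon n)$ of its pairs. In the models of Theorem 3, whp a single cycle covers all but $O(\varepsilon n)$ of its vertices. The implied constants do not depend on $\eta$ or $\varepsilon$.

*Proof.* In the exchange model, first reserve a number of altruists of each type that tends to infinity but is $o(n)$. Detaching their chains creates $o(n)$ further orphans. Open all cycles into paths, and orient undirected paths.

*Cutting.* Put $\ell=\lceil1/\varepsilon\rceil$, let $m$ be a large constant, and put $\delta=\varepsilon/(\ell m)$. Cut the orphans into pieces of $\ell$ blocks, each block having $m$ consecutive vertices. Discarding the remainders loses $O(\varepsilon n)$ vertices.

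Label each block by its most frequent arc type $(i,j)$. Then $K_{ij}>0$, and the block has at least $m/(2q^2)$ vertices of each of the types $i$ and $j$.

In each piece, form a *segment* running from the first block to the last block with the same label, and repeat on what remains. This gives at most $q^2$ segments per piece. Their end blocks contain $O(\varepsilon n)$ vertices in total. Discard the segments with only one block.

*Joining.* For each label, form an auxiliary digraph on the segments with that label. Put an arc $P\to P'$ if $G_1$ has an edge from the last block of $P$ to the first block of $P'$.

Let $k=\lceil\varepsilon n/(\ell m)\rceil$. From one set of $k$ segments to a disjoint one, there are at least $\varepsilon^2n^2/(4q^4\ell^2)$ candidate edges. Each is present with probability $\Omega(\eta/n)$. There are only $e^{O(n/m)}$ choices of the two sets. So for large $m$, whp there is an arc from every set of $k$ segments to every disjoint such set.

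A digraph with this property has a path missing fewer than $2k$ vertices [19]. To see this, run depth-first search until the finished and unvisited sets have equal size. There is no arc from the former to the latter, so both have size less than $k$. The remaining vertices form the stack, which is a path.

For each label, this path gives a path in $G$ containing all interior blocks of its segments. We obtain at most $q^2$ disjoint paths, with total loss $O(\varepsilon n)$. Discard those with fewer than $3\varepsilon n$ vertices.

*Finishing.* In the exchange model, some type occurs $\Omega(\varepsilon n)$ times among the first $\varepsilon n$ vertices of each path. Whp $G_2$ has an arc to one of these vertices from a reserved altruist, with distinct altruists for distinct paths. This turns the paths into chains.

In the other models there is at most one path. Whp $G_2$ has an edge from its last $\varepsilon n$ vertices to its first $\varepsilon n$ vertices, which closes a cycle. ∎

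### Proof of Theorems 1(a) and 3

An exchange gives a choice of states with no defects. A path or cycle gives a choice with at most two defects, losing at most two vertices. Proposition 5 therefore gives the upper bound $V_T$ for every $T$, and hence the upper bound $V$.

For the lower bound, fix $\eta$ and $\varepsilon$, and take $\delta$ from Lemma 12. Take optimal states for $Z_\lambda$ in $G'$. Since $Z_\lambda\ge0$, there are $O(n/\lambda)$ defects.

Keep the vertices with nonempty states and the edges claimed by both ends. They form a system of total value at least $Z_\lambda\ge(V^\eta-o(1))n$. Every orphan path has an endpoint that claims a defect, and there are $o(n)$ cycles. For large $T$ there are thus at most $\delta n$ orphans whp.

Lemma 12 gives chains, or a cycle, of value at least $(V^\eta-O(\varepsilon))n$. Let $\varepsilon,\eta\to0$ and apply Lemma 11. ∎

### Proof of Theorem 1(b)

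The optimum divided by $n$ is homogeneous and $O(1)$-Lipschitz in $w$. So $V$ extends as claimed, and the convergence in (a) is uniform on bounded sets of $w\ge0$. This is convergence of support functions, so $\operatorname{conv}\mathcal R_n\to\mathcal R$.

The same holds in $G'$ with a limit $\mathcal R^\eta$, and $\mathcal R^\eta\to\mathcal R$ by Lemma 11. By compactness and Carathéodory's theorem, it remains to approximate any convex combination of at most $q+1$ exchanges in $G'$ by a single exchange in $G$.

Encode an exchange as a bipartite matching from donors to patients, matching each unused pair to itself. This matching covers every patient.

Suppose two matchings $M$ and $M'$ each leave $o(n)$ patients uncovered, and let $p\in[0,1]$. Their symmetric difference consists of paths and cycles. Delete $O(n^{2/3})$ of its edges so that every component has at most $n^{1/3}$ edges. Keep $M\cap M'$. Independently in each component, use the edges of $M$ with probability $p$ and those of $M'$ otherwise.

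The result is a matching that leaves $o(n)$ patients uncovered. By Chebyshev's inequality, its numbers of non-self matches into each type are within $o(n)$ of the desired convex combination.

Repeat this at most $q$ times. The non-self matches then form a system with $o(n)$ orphans, because each path starts at an altruist or at an uncovered patient. Lemma 12 finishes the proof. ∎

### Proof of Corollary 2

The function
$$\phi(s)=\max\{\mathbf 1\cdot z:\ z\in\mathcal R,\ \mathbf 1_C\cdot z\ge s\}$$
is concave, and hence continuous for $s<V(\mathbf 1_C)$. By Theorem 1(b), the rule delivers $\big(\phi(\alpha V(\mathbf 1_C))+o(1)\big)n$ transplants. Lagrange duality gives $\phi(s)=\min_{\gamma\ge0}[V(\mathbf 1+\gamma\mathbf 1_C)-\gamma s]$. ∎

**Remark.** In contrast with the dense model [2], no fixed proportion of altruists makes fairness free. Suppose altruists have positive density, all $K_{ij}$ into pair types are positive, and $C$ is a nonempty proper set of pair types. Then linearly many components consist of one altruist who can serve either one patient in $C$ or a chain of two patients outside $C$. Hence $V(\mathbf 1)+V(\mathbf 1_C)>V(\mathbf 1+\mathbf 1_C)$. No point of $\mathcal R$ maximizes both objectives, so the limiting price is positive for $\alpha$ close to $1$.

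## 8. Proof of Theorem 4

Let $c=1+\varepsilon$. Let $\rho=2\varepsilon+O(\varepsilon^2)$ be the positive solution of $\rho=1-e^{-c\rho}$. Both sums in Theorem 3 have terms of the form
$$\Lambda(a,x)=\sup_\theta\,[\mathcal H(a,\theta)-x\theta].$$
In the directed case $\mathcal H=(1-e^{-ca})(1-e^{-\theta})$ with $\theta\ge0$. In the undirected case $\mathcal H=H(a,\theta/c)$ with $0\le\theta\le c$.

In both cases $\mathcal H$ is strictly concave in $\theta$ for $a>0$. It vanishes at $\theta=0$, with slope $1-e^{-ca}$. Concavity in $a$ gives $\mathcal H\le ca(1-e^{-\theta})$. So for $0<a<\rho$, the equation $\mathcal H(a,\theta)=a\theta$ has a unique positive root $\theta(a)$, and $\theta(a)\le c\rho$.

Taylor expansion gives, uniformly for bounded $s,z\ge0$,
$$\mathcal H(\varepsilon s,\varepsilon z)-\varepsilon^2sz=\varepsilon^3g(s,z)+O(\varepsilon^4).\tag{8}$$
In the directed case $g=sz\,(1-\frac{s+z}2)$. In the undirected case $g=m\,(M-M^2/2-m^2/6)$, where $m=\min(s,z)$ and $M=\max(s,z)$.

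Thus $\theta(\varepsilon s)/\varepsilon$ converges, locally uniformly on $(0,2)$, to the positive root $r(s)$ of $g(s,\cdot)$. In the directed case $r(s)=2-s$. In the undirected case
$$r(s)=\begin{cases}1+\sqrt{1-s^2/3}&s\le3/2,\\ \sqrt{3s(2-s)}&s\ge3/2.\end{cases}$$
In both cases $r\le2$. The integrals $\int_0^2r$ equal $2$ and $\frac32+\frac\pi{\sqrt3}$ respectively. In view of the factor $\frac12$ in $f$, it suffices to prove
$$\inf\sum_t\Lambda(x_{t-1},x_t)=\varepsilon^2\Big(\int_0^2r+o(1)\Big).$$

**Upper bound.** Iterating $a\mapsto1-e^{-ca}$ from $1$ costs nothing and converges to $\rho$. Since $\Lambda$ is continuous and $\Lambda(\rho,\rho)=0$, we can then move just below $\rho$ at arbitrarily small cost.

From $a\in(0,\rho)$, step to $a'=\partial_\theta\mathcal H(a,\theta(a))$. Strict concavity gives $0<a'<a$, and the step costs exactly $\theta(a)(a-a')$. Since $a$ and $\theta(a)$ are $O(\varepsilon)$, the explicit formulas give $a-a'=O(\varepsilon^2)$.

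The step map is continuous on $(0,\rho)$ and has no fixed point there, so the iterates tend to $0$. We may therefore finish by jumping to $0$ at arbitrarily small cost. After rescaling $a=\varepsilon s$, the total cost is $\varepsilon^2$ times a Riemann sum of mesh $O(\varepsilon)$ for the bounded function $\theta(\varepsilon s)/\varepsilon$. This sum tends to $\int_0^2r$.

**Lower bound.** By Proposition 5 we may take a nonincreasing trajectory. Fix $\delta>0$, and let $s_t$ be $x_t/\varepsilon$ clamped to $[\delta,2-\delta]$.

Consider a step with $d=s_{t-1}-s_t>0$. Since $\Lambda$ increases in its first argument and decreases in its second, the step costs at least $\Lambda(\varepsilon s_{t-1},\varepsilon s_t)$.

- If $d\le\sqrt\varepsilon$, choosing $\theta=\theta(\varepsilon s_{t-1})$ bounds this below by $\varepsilon^2d\,(r(s_{t-1})-o(1))$.
- If $d>\sqrt\varepsilon$, choosing $\theta=3\varepsilon$ and using (8) bounds it below by $3\varepsilon^2d-O(\varepsilon^3)\ge2\varepsilon^2d$.

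Either way the step costs at least $\varepsilon^2\big(\int_{s_t}^{s_{t-1}}r-o(1)\,d\big)$, uniformly in $t$. Summing gives $\varepsilon^2\big(\int_\delta^{2-\delta}r-o(1)\big)$. Let $\delta\to0$. ∎
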